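\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\OO{\mathcal{O}}
\newcommand\dd{\mathrm{d}}
\newcommand\hphi{\widehat{\varphi}}
\DeclareMathOperator\Card{Card}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Logarithmic bias and large values\\ in the sphere problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P(R)$ be the number of integer points in the three-dimensional ball of radius $R$, minus the volume of this ball. We prove that $P(R)=\Omega_\pm(R\log R)$. This improves the bound $R(\log R)^{1/2}$, obtained by Szeg\H{o} in 1926 for negative values and by Tsang in 2000 for positive values. The large values come from a bias. When $R$ is a random integer of size $T$, the mean of $P(R)/R$ is $-\frac{\pi}{2G}\log T+O(1)$, where $G$ is Catalan's constant, and when $R$ is a random half-integer it is $\frac{\pi}{4G}\log T+O(1)$. We also show that values of order $R\log R$ occur with both signs in almost every unit interval, and we extend the $\Omega_\pm$ estimate to all rational ellipsoids.
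\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

The sphere problem asks for the order of magnitude of
\[
P(R)=\Card\{v\in\Z^3 : |v|\leq R\}-\frac{4\pi}{3}R^3 ,
\]
which is also the remainder in the Weyl law of the torus $\R^3/2\pi\Z^3$. It is conjectured that $P(R)=O(R^{1+\varepsilon})$ for every $\varepsilon>0$. After the work of Chamizo and Iwaniec \cite{CI}, Heath-Brown \cite{HB99} obtained the upper bound $O(R^{21/16+\varepsilon})$. The present article concerns the other side of the problem, namely how large $P(R)$ can be. We refer to \cite{IKKN} for a survey of both questions.

In 1926, Szeg\H{o} \cite{Sz} proved that
\begin{equation}\label{eq:szego}
P(R)=\Omega_-\bigl(R(\log R)^{1/2}\bigr).
\end{equation}
Positive values turned out to be harder to produce. Adhikari and P\'etermann \cite{AP} obtained $\Omega_+(R\log\log R)$, and Tsang \cite{Ts} reached $\Omega_+(R(\log R)^{1/2})$; see \cite{Ku} for rational ellipsoids. As far as we know, the exponent $1/2$ in \eqref{eq:szego} has not been improved. It is already attained by the quadratic mean, since Jarn\'ik \cite{Ja}, see also Bleher and Dyson \cite{BD}, showed that for some $K>0$,
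\begin{equation}\label{eq:jarnik}
\frac1T\int_1^T\Bigl(\frac{P(R)}{R}\Bigr)^2\dd R\sim K\log T .
\end{equation}

The usual way to find large values starts from the formal expansion
\begin{equation}\label{eq:formal}
\frac{P(R)}{R}\approx-\frac1\pi\sum_{n\geq1}\frac{r(n)}{n}\cos\bigl(2\pi R\sqrt n\bigr),
\end{equation}
where $r(n)$ counts the representations of $n$ as a sum of three squares. One aligns many phases by Dirichlet's approximation theorem, or by a resonance argument such as Soundararajan's \cite{So}. With $R\leq T$ one can align about $\log T$ independent frequencies. As $r(n)$ has average order $\sqrt n$, the gain is $(\log T)^{1/2}$.

We use instead the frequencies which are all aligned at no cost, those for which $n=m^2$ is a square. The coefficient $r(m^2)/m^2$ has average order $1/m$, so their contribution diverges logarithmically whenever $R$ is an integer. To remove the other frequencies, we evaluate $P$ at a random point of an arithmetic progression of step one. This raises the exponent in \eqref{eq:szego} from $1/2$ to $1$, for both signs.

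Sorting the frequencies $\sqrt n$ by the squarefree part of $n$ is a classical device in the study of the planar error terms, see Heath-Brown \cite{HB92} and Bleher, Cheng, Dyson and Lebowitz \cite{BCDL}. In the plane each class gives an absolutely convergent series, and the bias at integer radii stays bounded after normalization. Dimension three is the first one in which a single class diverges.

\subsection{Arithmetic and probabilistic setting}

\subsubsection{Conventions}

We write $e(t)=e^{2\pi it}$ and $\widehat f(s)=\int f(u)e(-us)\,\dd u$. The distance from a real number $\rho$ to $\Z$ is denoted $\langle\rho\rangle$. The notations $f\ll g$ and $f=O(g)$ are synonymous. We write $f=\Omega_+(g)$ if $\limsup f/g>0$, $f=\Omega_-(g)$ if $\liminf f/g<0$, and $f=\Omega_\pm(g)$ if both hold. The letter $p$ denotes a prime.

\subsubsection{Arithmetic setting}

Let $\Lambda\subset\R^3$ be a lattice, with covolume $V$ and dual lattice $\Lambda^*$. We set
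\[
P_\Lambda(R)=\Card\{v\in\Lambda:|v|\leq R\}-\frac{4\pi}{3V}R^3 ,
\]
so that $P=P_{\Z^3}$. We call $\Lambda$ \emph{rational} if its Gram matrix is proportional to a rational matrix. Counting the points of a rational lattice in balls amounts to counting integer points in the dilates of a rational ellipsoid centered at the origin.

Let $\chi$ be the non-trivial character modulo $4$, and let
\[
G=\sum_{n\geq1}\frac{\chi(n)}{n^2},\qquad \kappa=\frac{\pi}{2G}=1.7149\ldots
\]
We denote by $\gamma$ the multiplicative function given for $k\geq1$ by
\begin{equation}\label{eq:gamma}
\gamma(2^k)=-2^{1-2k},\qquad \gamma(p^k)=\frac{(1-\chi(p))\,p^{2-2k}}{p^2-\chi(p)}\quad(p\text{ odd}).
\end{equation}
In particular $\gamma(1)=1$ and $\gamma(2)=-1/2$. We will use two known facts about $r(n)$. The first is Hurwitz's formula, proved in \cite{Ol}. With $\sigma$ the sum of divisors,
\begin{equation}\label{eq:hurwitz}
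r(m^2)=6\prod_{\substack{p^k\parallel m\\ p\text{ odd}}}\bigl(\sigma(p^k)-\chi(p)\sigma(p^{k-1})\bigr).
\end{equation}
The second is the following bound, for which an asymptotic formula is given in \cite{CKO}:
\begin{equation}\label{eq:r2}
\sum_{n\leq x}r(n)^2\ll x^2 .
\end{equation}

\subsubsection{Probabilistic model}\label{sec:model}

Let $w$ be a smooth probability density with compact support in $(0,\infty)$. Given $\xi\in\R$, $T_0\geq0$ and $L$ large in terms of $w$, let $Y$ be the random element of $\xi+\Z$ such that
\[
\PP(Y=y)\quad\text{is proportional to}\quad w\Bigl(\frac{y-T_0}{L}\Bigr).
\]
Note that $Y\gg L$.

We also fix, once and for all, a smooth even probability density $\varphi$ supported in $[-1,1]$ such that
\begin{equation}\label{eq:mono}
\hphi\ \text{ is non-negative and non-increasing on }[0,\infty).
\end{equation}
To construct it, let $\psi\geq0$ be a non-zero smooth even function, supported in $[-\frac12,\frac12]$ and non-increasing on $[0,\infty)$. Then $g=\psi*\psi$ is even and non-increasing on $[0,\infty)$, and we set $\varphi(u)=-c\,g'(u)/u$ with a normalizing constant $c>0$. One has $\hphi\,'(s)=-4\pi^2c\,s\,\widehat\psi(s)^2$, and $\hphi$ tends to zero at infinity, which gives \eqref{eq:mono}. Because of the support of $\varphi$, we also have $\hphi(s)\geq1/2$ for $|s|\leq1/6$.

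Let $U$ have density $\varphi$ and be independent of $Y$. For $0<\delta\leq1$, our random radius is
\[
X=Y+\delta U .
\]
Averaging over $U$ alone defines the smoothed error term
\[
P_{\Lambda,\delta}(R)=\E\bigl[P_\Lambda(R+\delta U)\bigr],
\]
which we write $P_\delta(R)$ when $\Lambda=\Z^3$.

\subsection{Statement of the results and outline of the proofs}

Our first result is the announced lower bound. It holds uniformly in short intervals.

\begin{theorem}\label{thm:omega}
There are absolute constants $C$ and $L_0$ such that, for $L_0\leq L\leq T$, the interval $[T,T+L]$ contains radii $R_-$ and $R_+$ with
\[
\frac{P(R_-)}{R_-}\leq-\kappa\log L+C\qquad\text{and}\qquad\frac{P(R_+)}{R_+}\geq\frac\kappa2\log L-C .
\]
In particular,
\[
\liminf_{R\to\infty}\frac{P(R)}{R\log R}\leq-\frac{\pi}{2G}\qquad\text{and}\qquad\limsup_{R\to\infty}\frac{P(R)}{R\log R}\geq\frac{\pi}{4G}.
\]
\end{theorem}

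The second result gives the mean of the unsmoothed error term along every rational progression of step one.

\begin{theorem}\label{thm:mean}
Let $a/q$ be a fraction in lowest terms with $q\geq1$, and let $w$ be a smooth probability density with compact support in $(0,\infty)$. As $T\to\infty$,
\[
\frac1T\sum_{R\in\frac aq+\Z}w\Bigl(\frac RT\Bigr)\frac{P(R)}{R}=-\kappa\,\gamma(q)\log T+O_{q,w}(1).
\]
\end{theorem}

Thus the mean square of $P(R)/R$ over integers $R\leq T$ is $\gg(\log T)^2$, in contrast with \eqref{eq:jarnik}. Numerical tables computed at integer radii are therefore not representative of the error term. The next result shows that large values are found near almost every integer and half-integer.

\begin{theorem}\label{thm:almost}
Let $\varepsilon>0$. For all but $O_\varepsilon(T/\log T)$ integers $k\in[T,2T]$, there are radii $R_-$ and $R_+$, within distance $T^{-1/4}$ of $k$ and $k+\frac12$ respectively, such that
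\[
\frac{P(R_-)}{R_-\log R_-}\leq-\frac\kappa3+\varepsilon\qquad\text{and}\qquad\frac{P(R_+)}{R_+\log R_+}\geq\frac\kappa6-\varepsilon .
\]
\end{theorem}

Finally, the phenomenon does not depend on the exact formula \eqref{eq:hurwitz}.

\begin{theorem}\label{thm:ellipsoid}
Let $\Lambda\subset\R^3$ be a rational lattice. There are $c>0$ and $L_0$, depending on $\Lambda$, such that for $L_0\leq L\leq T$ the interval $[T,T+L]$ contains radii $R_-$ and $R_+$ with
\[
P_\Lambda(R_-)\leq-cR_-\log L\qquad\text{and}\qquad P_\Lambda(R_+)\geq cR_+\log L .
\]
In particular $P_\Lambda(R)=\Omega_\pm(R\log R)$.
\end{theorem}

All four proofs go through the periodic function
\begin{equation}\label{eq:F}
F_\delta(\xi)=\sum_{\substack{v\in\Lambda^*\setminus\{0\}\\|v|\in\Z}}\frac{\hphi(\delta|v|)}{|v|^2}\cos\bigl(2\pi|v|\xi\bigr),
\end{equation}
which collects the dual vectors of integer length. In Section \ref{sec:random} we show that the mean of $P_\Lambda(X)/Y$ equals $-F_\delta(\xi)/(\pi V)$, up to a remainder coming from the vectors whose length is close to an integer.

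Section \ref{sec:sphere} treats the sphere. There $F_\delta$ is evaluated by Hurwitz's formula. The remainder is bounded by counting integer points on the hyperboloids $x^2+y^2+z^2-m^2=h$. This allows $\delta$ to be of order $1/L$, which gives the constants in Theorem \ref{thm:omega} and removes the smoothing in Theorem \ref{thm:mean}.

Section \ref{sec:ellipsoid} treats a general rational lattice. A parametrization of the vectors of integer length gives $F_\delta(0)\gg\log(1/\delta)$. The opposite sign comes from a prime at which the quadratic form is anisotropic. The two counting lemmas are proved in the appendices.

Implied constants may depend on $\Lambda$, $w$ and $\varphi$. They never depend on $T_0$, $L$ or $\delta$, and any dependence on $\xi$ is indicated.

\section{The error term at a random radius}\label{sec:random}

In this section $\Lambda$ is an arbitrary lattice of $\R^3$.

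\subsection{Trigonometric expansion}

We begin with a rigorous form of \eqref{eq:formal}.

\begin{lemma}\label{lem:expansion}
For $0<\delta\leq1$ and $R\geq2$,
\[
\frac{P_{\Lambda,\delta}(R)}{R}=-\frac1{\pi V}\sum_{v\in\Lambda^*\setminus\{0\}}\frac{\hphi(\delta|v|)}{|v|^2}\cos\bigl(2\pi R|v|\bigr)+O\Bigl(\frac{\log(2/\delta)}{R}\Bigr).
\]
\end{lemma}

\begin{proof}
The function $x\mapsto\PP(|x|\leq R+\delta U)$ is smooth and compactly supported on $\R^3$, so Poisson summation applies to it. The zero frequency cancels the volume term. At a frequency of length $\rho>0$, the Fourier transform of the indicator of the ball of radius $t$ is
\[
b_t(\rho)=-\frac{t\cos(2\pi t\rho)}{\pi\rho^2}+\frac{\sin(2\pi t\rho)}{2\pi^2\rho^3}.
\]
Hence $P_{\Lambda,\delta}(R)=V^{-1}\sum_{v\neq0}\E[b_{R+\delta U}(|v|)]$. As $U$ is symmetric and $\hphi\,'(s)=-2\pi\E[U\sin(2\pi sU)]$,
\[
\E\bigl[b_{R+\delta U}(\rho)\bigr]=-\frac{R\,\hphi(\delta\rho)}{\pi\rho^2}\cos(2\pi R\rho)+\frac{\hphi(\delta\rho)-\delta\rho\,\hphi\,'(\delta\rho)}{2\pi^2\rho^3}\sin(2\pi R\rho).
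\]
The last term is $O(\rho^{-3}(1+\delta\rho)^{-1})$, and its sum over $\Lambda^*\setminus\{0\}$ is $O(\log(2/\delta))$.
\end{proof}

\subsection{Selection of the integer frequencies}

Averaging over $Y$ leaves the integer frequencies untouched and damps the others.

\begin{lemma}\label{lem:comb}
If $\rho\in\Z$, then $e(\rho Y)=e(\rho\xi)$. For all $\rho\in\R$ and $A\geq2$,
\[
\bigl|\E[e(\rho Y)]\bigr|\ll_A\bigl(1+L\langle\rho\rangle\bigr)^{-A}.
\]
\end{lemma}

\begin{proof}
The first assertion holds because $Y-\xi\in\Z$. By Poisson summation,
\begin{equation}\label{eq:poisson}
\frac1L\sum_{y\in\xi+\Z}w\Bigl(\frac{y-T_0}{L}\Bigr)e(\rho y)=\sum_{m\in\Z}e\bigl(m\xi+(\rho-m)T_0\bigr)\,\widehat w\bigl(L(m-\rho)\bigr).
\end{equation}
Since $\widehat w$ decays rapidly, the right-hand side is $O_A((1+L\langle\rho\rangle)^{-A})$. For $\rho=0$ it equals $1+O(1/L)$, and $\E[e(\rho Y)]$ is the quotient of these two quantities.
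\end{proof}

Suppose that $L^{-2}\leq\delta\leq1$. As $Y\gg L$, the remainder in Lemma \ref{lem:expansion} is bounded at $R=Y$. Taking expectations and applying Lemma \ref{lem:comb} with $A=3$, we obtain
\begin{equation}\label{eq:repr}
\E\Bigl[\frac{P_\Lambda(X)}{Y}\Bigr]=\E\Bigl[\frac{P_{\Lambda,\delta}(Y)}{Y}\Bigr]=-\frac{F_\delta(\xi)}{\pi V}+O\bigl(1+\mathcal R(\delta,L)\bigr),
\end{equation}
where
\[
\mathcal R(\delta,L)=\sum_{\substack{v\in\Lambda^*\\|v|\notin\Z}}\frac{\hphi(\delta|v|)}{|v|^2}\bigl(1+L\langle|v|\rangle\bigr)^{-3}.
\]
The following observation converts this mean value into individual values.

\begin{lemma}\label{lem:values}
Assume that $w$ is supported in $[\frac14,\frac34]$, that $4\leq L\leq T$ and that $T_0=T$. Let $\mu=\E[P_\Lambda(X)/Y]$. There are $R_-,R_+\in[T,T+L]$ such that
\[
\frac{P_\Lambda(R_-)}{R_-}\leq\mu+\frac{|\mu|}T\qquad\text{and}\qquad\frac{P_\Lambda(R_+)}{R_+}\geq\mu-\frac{|\mu|}T .
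\]
\end{lemma}

\begin{proof}
We always have $X\in[T,T+L]$ and $|Y/X-1|\leq1/T$. Some outcome satisfies $P_\Lambda(X)\leq\mu Y$, and some outcome satisfies $P_\Lambda(X)\geq\mu Y$. It remains to divide by $X$.
\end{proof}

\section{Large values for the sphere}\label{sec:sphere}

Throughout this section $\Lambda=\Lambda^*=\Z^3$ and $V=1$.

\subsection{Contribution of the squares}

\begin{lemma}\label{lem:squares}
For $a/q$ in lowest terms and $0<\delta\leq1$,
\[
\frac1\pi F_\delta\Bigl(\frac aq\Bigr)=\kappa\,\gamma(q)\log\frac1\delta+O(q).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:hurwitz}, the function $r(m^2)/(6m)$ is multiplicative. Its value is $2^{-k}$ at $2^k$, and $1+(1-\chi(p))(p^{-1}+\dots+p^{-k})$ at an odd prime power $p^k$. Therefore
\begin{equation}\label{eq:beta}
\frac{r(m^2)}{6m}=\sum_{d\mid m}\beta(d),
\end{equation}
where $\beta$ is multiplicative, with $\beta(2^k)=-2^{-k}$ and $\beta(p^k)=(1-\chi(p))p^{-k}$ for odd $p$. In particular $\beta(d)\ll d^{-1/2}$. Writing $m=dk$ in \eqref{eq:F}, we get
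\[
F_\delta\Bigl(\frac aq\Bigr)=6\sum_{d\geq1}\frac{\beta(d)}d\,S_d,\qquad S_d=\sum_{k\geq1}\frac{\hphi(\delta dk)}k\cos\Bigl(\frac{2\pi kda}q\Bigr).
\]
If $q\nmid d$, the partial sums of the cosines are $O(q)$. By \eqref{eq:mono} the weights $\hphi(\delta dk)/k$ decrease and lie in $[0,1]$, so Abel summation gives $S_d=O(q)$.

If $q\mid d$, the cosines are equal to one. We use $\hphi(s)=1+O(s)$ for $s\leq1$ and $\hphi(s)=O(1/s)$ for $s>1$, and find
\[
S_d=\max\Bigl(0,\log\frac1{\delta d}\Bigr)+O(1)=\log\frac1\delta+O(\log 2d).
\]
It follows that
\begin{equation}\label{eq:Fasym}
F_\delta\Bigl(\frac aq\Bigr)=6\Bigl(\sum_{q\mid d}\frac{\beta(d)}d\Bigr)\log\frac1\delta+O(q).
\end{equation}

The Euler factor of $\sum_d\beta(d)/d$ is $2/3$ at $2$, and $(1-\chi(p)p^{-2})/(1-p^{-2})$ at an odd prime. Hence
\[
\sum_{d\geq1}\frac{\beta(d)}d=\frac23\cdot\frac{\pi^2}8\cdot\frac1G=\frac{\pi\kappa}6 .
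\]
If $p^k\parallel q$ with $k\geq1$, the condition $q\mid d$ replaces the factor at $p$ with $\sum_{j\geq k}\beta(p^j)p^{-j}$. This equals $-\frac43\,4^{-k}$ for $p=2$, and $(1-\chi(p))p^{-2k}/(1-p^{-2})$ otherwise. In both cases the factor is multiplied by the number $\gamma(p^k)$ of \eqref{eq:gamma}. Inserting this in \eqref{eq:Fasym} proves the lemma.
\end{proof}

\subsection{Contribution of the non-squares}

When $\delta$ is of order $1/L$, the integers $n=m^2+h$ with $m$ of order $L$ and $h$ bounded are damped by neither of the two averages. The pointwise estimate $r(n)\ll\sqrt n\log 2n$ would bound their contribution by $O(\log L)$, which is the size of the main term. We use instead the following average bound, proved in Appendix \ref{app:hyperboloid}.

\begin{lemma}\label{lem:hyperboloid}
For integers $h$ and $M$ with $1\leq|h|\leq M$, and with the convention $r(n)=0$ for $n<0$,
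\[
\sum_{1\leq m\leq M}r(m^2+h)\ll|h|M^2 .
\]
\end{lemma}

\begin{lemma}\label{lem:nonsquares}
Let $0<\eta\leq1$. Then $\mathcal R(\eta/L,L)=O_\eta(1)$.
\end{lemma}

\begin{proof}
Let $n\geq1$ be a non-square, and let $m\geq1$ be the integer nearest to $\sqrt n$. Then $n=m^2+h$ with $1\leq|h|\leq m$, and
\[
\sqrt n\geq\frac m2,\qquad\langle\sqrt n\rangle=\frac{|h|}{\sqrt n+m}\geq\frac{|h|}{3m}.
\]
Let $M$ be a power of two. For $M\leq m<2M$ we have $\hphi(\eta\sqrt n/L)\ll_\eta(1+M/L)^{-4}$. By Lemma \ref{lem:hyperboloid}, these values of $m$ contribute to $\mathcal R(\eta/L,L)$ at most a constant, depending on $\eta$, times
\[
\frac{1}{M^2}\Bigl(1+\frac ML\Bigr)^{-4}\sum_{1\leq|h|\leq2M}\Bigl(\frac M{L|h|}\Bigr)^3\sum_{m\leq2M}r(m^2+h)\ll\Bigl(\frac ML\Bigr)^3\Bigl(1+\frac ML\Bigr)^{-4}.
\]
The sum of the right-hand side over all powers of two is bounded independently of $L$.
\end{proof}

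\subsection{Mean values along progressions}

Take $\xi=a/q$ in lowest terms, $\delta=\eta/L$ and $L\geq1/\eta$. Formula \eqref{eq:repr} and Lemmas \ref{lem:squares} and \ref{lem:nonsquares} give, uniformly in $T_0\geq0$,
\begin{equation}\label{eq:main}
\E\Bigl[\frac{P(X)}Y\Bigr]=\E\Bigl[\frac{P_\delta(Y)}Y\Bigr]=-\kappa\,\gamma(q)\log L+O_{q,\eta}(1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:omega}]
Fix $w$ supported in $[\frac14,\frac34]$, and take $T_0=T$ and $\eta=1$. The mean \eqref{eq:main} equals $-\kappa\log L+O(1)$ for $\xi=0$, and $\frac\kappa2\log L+O(1)$ for $\xi=\frac12$. Since $\log L\leq T$, Lemma \ref{lem:values} provides $R_-$ in the first case and $R_+$ in the second. The last assertion follows on taking $L=T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mean}]
Take $\xi=a/q$, $T_0=0$ and $L=T$. As $Y\ll T$, we can choose $\eta$, depending only on $q$ and $w$, such that
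\[
\bigl|(Y+\delta u)^2-Y^2\bigr|<q^{-2}\qquad\text{for }|u|\leq1 .
\]
Now $Y^2\in q^{-2}\Z$, so no integer other than possibly $Y^2$ lies within distance less than $q^{-2}$ of $Y^2$. The ball of radius $Y+\delta u$ thus contains the same lattice points as the ball of radius $Y$ when $u\geq0$. It contains $r(Y^2)$ fewer when $u<0$, where $r(Y^2)=0$ if $q>1$. Taking the volume term into account,
\[
P_\delta(Y)=P(Y)-\tfrac12r(Y^2)-4\pi Y\delta^2\,\E[U^2].
\]
By \eqref{eq:beta}, $\sum_{m\leq x}r(m^2)/m\leq6x\sum_d|\beta(d)|/d\ll x$. Each value of $Y$ has probability $O(1/T)$, so $\E[r(Y^2)/Y]=O(1)$. We deduce from \eqref{eq:main} that
\[
\E\Bigl[\frac{P(Y)}Y\Bigr]=-\kappa\,\gamma(q)\log T+O_{q,w}(1).
\]
This is the statement, because $\sum_{y\in\xi+\Z}w(y/T)=T+O(1)$ by \eqref{eq:poisson}.
\end{proof}

\subsection{A variance estimate}

With a coarser smoothing, the non-square frequencies are well separated modulo one. Their contribution is then small in mean square.

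\begin{lemma}\label{lem:variance}
Let $0<\theta<1/3$. Take $\xi=a/q$ in lowest terms, $T_0=0$, $L=T$ and $\delta=T^{-\theta}$. Then
\[
\E\Bigl[\Bigl(\frac{P_\delta(Y)}Y+\kappa\,\gamma(q)\,\theta\log T\Bigr)^2\Bigr]\ll_{q,\theta}\log T .
\]
\end{lemma}

\begin{proof}
Fix $\theta<\theta'<1/3$ and set $N=T^{2\theta'}$. In Lemma \ref{lem:expansion}, the vectors with $|v|^2>N$ contribute $O_A(\sqrt N(\delta\sqrt N)^{-A})$ in absolute value, which is bounded for large $A$. Hence, by Lemma \ref{lem:squares},
\[
\frac{P_\delta(Y)}Y=-\kappa\,\gamma(q)\,\theta\log T-\frac{S}\pi+O_{q,\theta}(1),\qquad S=\sum_{\substack{n\leq N\\ \sqrt n\notin\Z}}\frac{r(n)}n\,\hphi(\delta\sqrt n)\cos\bigl(2\pi Y\sqrt n\bigr).
\]
Expanding $\E[S^2]$ produces the frequencies $\rho=\sqrt n\pm\sqrt{n'}$, with $n,n'\leq N$ non-squares. If such a $\rho$ were a non-zero integer, then $\sqrt n=(\rho^2+n-n')/(2\rho)$ would be rational. So $\rho\in\Z$ only when $n=n'$ and the sign is negative.

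In every other case, let $k$ be the integer nearest to $\rho$. Then $\rho-k$ is a non-zero algebraic integer of degree at most four, and its conjugates are $O(\sqrt N)$. Its norm is at least one in absolute value, so $\langle\rho\rangle\gg N^{-3/2}$. Lemma \ref{lem:comb} now gives
\[
\E[S^2]\leq\frac12\sum_{n\leq N}\frac{r(n)^2}{n^2}+O_A\Bigl(T^{-(1-3\theta')A}\Bigl(\sum_{n\leq N}\frac{r(n)}n\Bigr)^2\Bigr).
\]
The first term is $O(\log T)$ by \eqref{eq:r2}, and the second is bounded for large $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:almost}]
Choose $\theta\in(\frac14,\frac13)$ with $\kappa(\frac13-\theta)<\varepsilon/3$, and choose $w$ positive on $[1,3]$. Let $\xi=0$ or $\xi=\frac12$, so that $q=1$ or $q=2$. For every integer $k\in[T,2T]$ we have $\PP(Y=k+\xi)\gg1/T$. By Lemma \ref{lem:variance} and Chebyshev's inequality, all but $O_\varepsilon(T/\log T)$ of these integers satisfy, for both values of $\xi$,
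\[
\Bigl|\frac{P_\delta(k+\xi)}{k+\xi}+\kappa\,\gamma(q)\,\theta\log T\Bigr|\leq\frac\varepsilon3\log T .
\]
Since $P_\delta$ is an average of $P$, there is $R_-$ within $\delta$ of $k$ with $P(R_-)\leq P_\delta(k)$. Likewise there is $R_+$ within $\delta$ of $k+\frac12$ with $P(R_+)\geq P_\delta(k+\frac12)$. These radii have the required properties when $T$ is large.
\end{proof}

\begin{remark}
We expect $R\log R$ to be the true maximal order, for the following heuristic reason. Truncate \eqref{eq:formal} at $n\leq T^2$, and replace the numbers $R\sqrt d$ modulo one, for $d$ squarefree, by independent uniform variables. The class $n=dm^2$ then has logarithmic singularities, hence exponential tails, and the total variance is of order $\log T$. In this model a value $\lambda\log T$ with $\lambda$ large should have probability at most $T^{-c\lambda}$. The lattice point count jumps only $O(T^2)$ times on $[T,2T]$, which suggests $P(R)=O(R\log R)$. We prove no upper bound here, and we do not claim that the constants in Theorem \ref{thm:omega} are optimal.
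\end{remark}

\section{Large values for rational ellipsoids}\label{sec:ellipsoid}

Let $\Lambda$ be a rational lattice. Dilating $\Lambda$ only changes the constants in Theorem \ref{thm:ellipsoid}, so we may assume that $\Lambda^*$ contains a unit vector $v_0$. The Gram matrix of $\Lambda^*$ is then rational. We fix an integer $D\geq1$ such that $D|v|^2\in\Z$ for all $v\in\Lambda^*$.

\subsection{Vectors of integer length}

The next lemma replaces Hurwitz's formula. It is proved in Appendix \ref{app:cone}.

\begin{lemma}\label{lem:cone}
For $M\geq1$, the number of $v\in\Lambda^*$ such that $|v|\in\Z\cap[1,M]$ is $\gg M^2$.
\end{lemma}

Recall that $\hphi\geq0$, and that $\hphi\geq1/2$ on $[0,1/6]$. Lemma \ref{lem:cone} and partial summation give, for $\delta$ small enough,
\begin{equation}\label{eq:F0}
F_\delta(0)\geq\frac12\sum_{\substack{0<|v|\leq1/(6\delta)\\|v|\in\Z}}\frac1{|v|^2}\gg\log\frac1\delta .
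\end{equation}

\subsection{Change of sign at an anisotropic prime}

A cosine series which is large at the origin need not take large negative values, as $\sum\cos(2\pi m\xi)/m$ shows. In our case it does, for an arithmetic reason which generalizes the identity $r(4n)=r(n)$.

\begin{lemma}\label{lem:sign}
There is an integer $q\geq2$, depending only on $\Lambda$, such that for all $0<\delta\leq1$,
\[
\min_{1\leq a<q}F_\delta\Bigl(\frac aq\Bigr)\leq-\frac{F_\delta(0)}{2q}.
\]
\end{lemma}

\begin{proof}
Identify $\Lambda^*$ with $\Z^3$, and consider the integer-valued quadratic form $A(v)=D|v|^2$. By Hilbert's reciprocity law, a non-degenerate ternary form over $\Q$ is anisotropic at an even number of places, see \cite[Ch.~III and IV]{Se}. Being positive definite, $A$ is anisotropic over $\R$. It is therefore anisotropic over $\Q_p$ for some prime $p$.

Then $A$ does not vanish on the compact set $\Z_p^3\setminus p\Z_p^3$, so its $p$-adic valuation on this set is at most $2\ell$, for some integer $\ell\geq0$. Put
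\[
q=p^{2\ell+1},\qquad s=p^{\ell+1}.
\]
Let $v\in\Lambda^*$ be non-zero with $|v|\in q\Z$, and write $v=p^jv_1$ with $v_1\in\Lambda^*\setminus p\Lambda^*$. The valuation of $A(v)$ is at least $4\ell+2$ and at most $2j+2\ell$, hence $j\geq\ell+1$. Thus $v=sv'$ with $v'\in\Lambda^*$, and $|v'|\in\Z$ because $s\mid q$.

By orthogonality, and then by \eqref{eq:mono},
\[
\sum_{a=0}^{q-1}F_\delta\Bigl(\frac aq\Bigr)=q\sum_{\substack{v\neq0\\|v|\in q\Z}}\frac{\hphi(\delta|v|)}{|v|^2}\leq\frac q{s^2}\sum_{\substack{v'\neq0\\|v'|\in\Z}}\frac{\hphi(\delta s|v'|)}{|v'|^2}\leq\frac{F_\delta(0)}p\leq\frac{F_\delta(0)}2 .
\]
The $q-1$ terms with $a\neq0$ therefore add up to at most $-F_\delta(0)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ellipsoid}]
Fix $w$ supported in $[\frac14,\frac34]$, and take $T_0=T$ and $\delta=L^{-1/2}$. We first check that $\mathcal R(\delta,L)=O(1)$. If $|v|\notin\Z$ and $m$ is the nearest integer, then $\bigl||v|^2-m^2\bigr|\geq1/D$, and so
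\[
\langle|v|\rangle\geq\frac1{D(2|v|+1)}.
\]
For $|v|\leq L^{3/4}$ this gives $L\langle|v|\rangle\gg L^{1/4}$. For the longer vectors we use $\hphi(t)\ll t^{-3}$. We obtain
\[
\mathcal R(\delta,L)\ll L^{-3/4}\sum_{0<|v|\leq L^{3/4}}|v|^{-2}+L^{3/2}\sum_{|v|>L^{3/4}}|v|^{-5}\ll1 .
\]
By \eqref{eq:repr}, we have uniformly in $\xi$
\[
\E\Bigl[\frac{P_\Lambda(X)}Y\Bigr]=-\frac{F_\delta(\xi)}{\pi V}+O(1).
\]
By \eqref{eq:F0} and Lemma \ref{lem:sign}, there is $c>0$ such that, for large $L$, this mean is at most $-2c\log L$ when $\xi=0$, and at least $2c\log L$ for some $\xi=a/q$. Lemma \ref{lem:values} concludes the proof.
\end{proof}

\appendix

\section{Proof of the counting estimate on hyperboloids}\label{app:hyperboloid}

\begin{proof}[Proof of Lemma \ref{lem:hyperboloid}]
We count the integer solutions of $x^2+y^2+z^2=m^2+h$ with $1\leq m\leq M$. At the cost of a factor two we may assume $z\geq0$, and then $z\leq M$. Set $a=m-z$ and $b=m+z$, so that
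\[
x^2+y^2=ab+h,\qquad a\leq M,\qquad1\leq b\leq2M .
\]
If $a\leq0$, then $x^2+y^2\leq|h|$. There are $O(|h|)$ choices for $(x,y)$ and $O(M^2)$ choices for $(m,z)$, which is acceptable.

If $a\geq1$, the solution is determined by $(a,x,y)$, and
\[
x^2+y^2\equiv h\pmod a,\qquad x^2+y^2\leq3Ma .
\]
The radius $\sqrt{3Ma}$ of this disc is at least $a$. The disc therefore contains $O(M/a)$ points of each class of $\Z^2$ modulo $a$. Let $\nu(a)$ be the number of solutions of the congruence in $(\Z/a\Z)^2$. It suffices to prove that
\begin{equation}\label{eq:nu}
\sum_{a\leq M}\frac{\nu(a)}a\ll|h|M .
\end{equation}

We detect the congruence with additive characters and reduce the fractions to lowest terms. This gives
\[
\frac{\nu(a)}a=\sum_{q\mid a}\frac{B(q)}{q^2},\qquad B(q)=\sum_{\substack{c\bmod q\\(c,q)=1}}\Bigl(\sum_{x\bmod q}e\Bigl(\frac{cx^2}q\Bigr)\Bigr)^2e\Bigl(-\frac{ch}q\Bigr).
\]
The square of the Gauss sum equals $\chi(q)q$ if $q$ is odd, and it vanishes if $q\equiv2\pmod4$. If $4\mid q$, it equals
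\[
2i\chi(c)q=q\bigl(e(c/4)-e(-c/4)\bigr).
\]
In terms of the Ramanujan sums $c_q$, we thus have $B(q)=\chi(q)q\,c_q(h)$ for odd $q$, and
\[
B(q)=q\bigl(c_q(q/4-h)-c_q(q/4+h)\bigr)\qquad\text{for }4\mid q .
\]
Recall that $|c_q(k)|\leq\gcd(q,k)$, and note that $\gcd(q,q/4\pm h)$ divides $4h$. Hence $|B(q)|\leq8|h|q$ in all cases, and
\[
\sum_{a\leq M}\frac{\nu(a)}a\leq8|h|\sum_{q\leq M}\frac1q\cdot\frac Mq\ll|h|M ,
\]
which is \eqref{eq:nu}.
\end{proof}

\section{Proof of the counting estimate on the cone}\label{app:cone}

\begin{proof}[Proof of Lemma \ref{lem:cone}]
The vector $v_0$ settles the case of bounded $M$. For large $M$ we adapt the classical parametrization of Pythagorean quadruples by pairs of Gaussian integers.

The Gram matrix of $\Lambda^*$ is rational, so there are non-zero $v_1,v_2\in\Lambda^*$ such that $v_0,v_1,v_2$ are orthogonal. Put $A_j=|v_j|^2\in\Q$ and $\omega=i\sqrt{A_2/A_1}$. Let $\OO$ be the ring of integers of the imaginary quadratic field $\mathbb K=\Q(\omega)$. Fix an integer $H\geq1$ such that $H\OO\subset\Z+\Z\omega$ and $HA_1\in\Z$.

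For $(\alpha_1,\alpha_2)\in\OO^2$, write $\alpha_1\overline{\alpha_2}=x+y\omega$ with $x,y\in\Q$, and set
\[
v(\alpha_1,\alpha_2)=H\Bigl(\bigl(|\alpha_2|^2-A_1|\alpha_1|^2\bigr)v_0+2x\,v_1+2y\,v_2\Bigr)\in\Lambda^* .
\]
Since $A_1x^2+A_2y^2=A_1|\alpha_1|^2|\alpha_2|^2$, we have
\[
|v(\alpha_1,\alpha_2)|=H\bigl(|\alpha_2|^2+A_1|\alpha_1|^2\bigr)\in\Z .
\]

The vector $v(\alpha_1,\alpha_2)$ determines $|\alpha_1|^2$, $|\alpha_2|^2$ and $\alpha_1\overline{\alpha_2}$. It therefore determines a non-zero pair $(\alpha_1,\alpha_2)$ up to multiplication by an element $u\in\mathbb K$ of modulus one. Call a pair coprime if it generates the ideal $\OO$. If a pair and its multiple by $u$ are both coprime, then $u$ is a unit. So the map $v$ is at most six-to-one on coprime pairs. It remains to see that there are $\gg t^2$ coprime pairs with $|\alpha_1|^2,|\alpha_2|^2\leq t$ when $t$ is large, and then to take $t=M/(H(1+A_1))$.

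For a non-zero ideal $\mathfrak d$ of norm $N\mathfrak d$, let $n_{\mathfrak d}$ be the number of $\alpha\in\mathfrak d$ with $|\alpha|^2\leq t$. If $N\mathfrak d>t$, then $n_{\mathfrak d}=1$. The ideals form finitely many similarity classes of planar lattices. Hence there is $c_{\mathbb K}>0$ such that, uniformly for $N\mathfrak d\leq t$,
\[
n_{\mathfrak d}=c_{\mathbb K}\frac t{N\mathfrak d}+O\Bigl(\Bigl(\frac t{N\mathfrak d}\Bigr)^{1/2}\Bigr).
\]
By M\"obius inversion, the number of coprime pairs in question is
\[
\sum_{N\mathfrak d\leq t}\mu(\mathfrak d)\bigl(n_{\mathfrak d}^2-1\bigr)=\frac{c_{\mathbb K}^2}{\zeta_{\mathbb K}(2)}\,t^2+O\bigl(t^{3/2}\bigr),
\]
which completes the proof.
\end{proof}

\end{document}
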